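# A uniform exceptional set in the general abc conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vojta's generalization of the $abc$ conjecture is a height inequality for algebraic points of bounded degree. It holds outside an exceptional subset that may depend on the ground field. We show that this conjecture, proofs of which have recently been announced, implies a stronger form in which the exceptional subset is the same for all number fields. Moreover, one exceptional subset serves for points of all degrees if the discriminant term is multiplied by a constant. The main step is an unconditional inequality for subvarieties of arbitrary dimension and degree.

&nbsp;

In [V2], Vojta formulated a common generalization of the $abc$ conjecture and of his conjecture on algebraic points of bounded degree. He observed that the exceptional subset $Z$ is its most elusive ingredient. Two proofs of the conjecture were announced in December 2026, one by Alpöge and a collaborator and one by OpenAI [O]. This note is about $Z$.

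As the conjecture is stated, $Z$ may grow with the ground field and with the degree of the points. Levin [L1] showed that the growth with the degree is unavoidable. He suggested that it might disappear if the discriminant term is multiplied by $\dim X$, as it was in [V1]. We prove that $Z$ need not grow with the ground field, and that it need not grow with the degree once the discriminant term is multiplied by a suitable constant.

Section 1 fixes notation, and Section 2 states the theorem and discusses its consequences and its limits. Sections 3 and 4 prove a geometric inequality, by reduction modulo a large prime. Section 5 deduces the theorem for rational points and the empty divisor. Sections 6 and 7 bring in the truncated counting function and the relative discriminant.

## §1. Notation

For a place $v$ of a number field $k$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and put $v(x)=-\log|x|_v$. If $v$ is finite, let $\ell_v$ be the value of $v$ on a uniformizer. We write
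$$\int\phi=\sum_v\frac{[k_v:\mathbb Q_v]}{[k:\mathbb Q]}\,\phi(v),\qquad d(k)=\frac{\log|D_k|}{[k:\mathbb Q]} .$$
Heights are absolute and logarithmic. Line sheaves are written additively.

Let $D$ be an effective divisor on a projective variety. Fix a Weil function $\lambda_D\ge0$, given at finite places by an integral model. For a $k$-rational point $P\notin D$, the **truncated counting function** $N^{(1)}_k(D,P)$ is the integral of $\ell_v$ over the finite places with $\lambda_D(P,v)>0$. Thus
$$N_k^{(1)}(D,P)\le h_{D_{\rm red}}(P)+O(1).\tag{1.1}$$
If $E/k$ is finite, then
$$d(E)-d(k)\ge\int(\ell_v-\ell_w),\tag{1.2}$$
where the integral is over the finite places $w$ of $E$, and $w\mid v$. So enlarging $k$ does not increase $N^{(1)}_k$, and does not decrease $N^{(1)}_k+d(k)$. Since also $d(kk_1)\le d(k)+d(k_1)$, we may always replace a varying field $k$ by its compositum with a fixed field $k_1$.

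The symbol $O(1)$ denotes a quantity bounded independently of the point and of $k$. The symbol $O^*(1)$ denotes a quantity whose bound may also depend on $[k:\mathbb Q]$, but not otherwise on $k$. Finally, $O_v(1)$ has a bound that depends only on the place of $\mathbb Q$ below $v$ and is zero for almost all such places.

A sequence of points or subvarieties of a variety over $\overline{\mathbb Q}$ is **generic** if each proper closed subset contains only finitely many of its terms. There are only countably many such subsets.

Let $V$ be smooth and projective. A class $\alpha\in N_1(V)_{\mathbb R}$ is **movable** if it is nonnegative on effective divisors (see [BDPP]). For $\delta\ge0$, we say that $\alpha$ is **$\delta$-bounded** if
$$L\cdot\alpha\le q\delta\qquad\text{for all } q\ge0\text{ and all line sheaves }L\text{ with a nonzero map }L\to\Omega_V^{\otimes q}.$$
The case $q=0$ says that $\alpha$ is movable. If $\pi:V'\to V$ is a birational morphism of smooth projective varieties, then $\pi^*\alpha$ is again $\delta$-bounded, because $L\cdot\pi^*\alpha=\pi_*L\cdot\alpha$.

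Let $H$ be ample on $V$, and let $(P_i)$ be generic with $h_H(P_i)\to\infty$. Numerically trivial line sheaves have height $o(h_H)$. After passing to a subsequence, the formula
$$L\cdot\alpha=\lim h_L(P_i)/h_H(P_i)$$
therefore defines a nonzero movable class, the **class of the sequence**.

## §2. The theorem

*In this section $X$ is a smooth projective variety of positive dimension over a number field $k_0$, $D$ is a normal crossings divisor on $X$, and $A$ is a big line sheaf. We fix $\epsilon>0$ and an integer $s\ge1$.*

The following is Conjecture 2.3 of [V2] for number fields.

**Theorem 2.1** (announced in [O]; see also [L2, §1]). *There is a proper closed subset $Z\subset X$ such that*
$$h_{K_X+D}(P)\le N^{(1)}_{k_0(P)}(D,P)+d(k_0(P))+\epsilon h_A(P)+O(1)$$
*for all $P\in X(\overline{\mathbb Q})\setminus Z$ with $[k_0(P):k_0]\le s$.*

Our main result is that Theorem 2.1, for all varieties, implies the following statement. Theorem 2.1 is used once, in Proposition 5.2.

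**Theorem 2.2.** *There are a proper closed subset $Z\subset X$ and a constant $C$, depending only on $X,D,A,\epsilon,s$, with the following property. For every number field $k\supseteq k_0$ and every $P\in X(\overline{\mathbb Q})\setminus Z$ with $[k(P):k]\le s$,*
$$h_{K_X+D}(P)\le N^{(1)}_{k(P)}(D,P)+d(k(P))+C\,d(k)+\epsilon h_A(P)+O^*(1).\tag{2.2.1}$$

Fixing $k$ gives the first corollary. Taking $s=1$ and $k=k_0(P)$ gives the second.

**Corollary 2.3.** *The set $Z$ in Theorem 2.1 can be chosen so that it works over every finite extension of $k_0$. In particular, the exceptional set in Vojta's Main Conjecture for rational points,*
$$m_S(D,P)+h_{K_X}(P)\le\epsilon h_A(P)+O_{k,S}(1),$$
*can be chosen independently of the number field $k$ and the finite set of places $S$.*

**Corollary 2.4.** *There are a proper closed subset $Z\subset X$, a constant $C$ and a function $\beta$ such that*
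$$h_{K_X+D}(P)\le N^{(1)}_{k_0(P)}(D,P)+C\,d(k_0(P))+\epsilon h_A(P)+\beta([k_0(P):k_0])$$
*for all $P\in X(\overline{\mathbb Q})\setminus Z$.*

Consider, for example, the "$abcde\dots$ conjecture" of [V2]. Given $n\ge3$ and $\epsilon>0$, there is a single proper closed subset of the hyperplane $x_1+\dots+x_n=0$ outside which, over every number field $k$,
$$h([x_1:\dots:x_n])\le\frac{1+\epsilon}{[k:\mathbb Q]}\sum_{\mathfrak p}\log N\mathfrak p+C\,d(k)+O^*(1).$$
The sum is over the primes at which the $x_i$ do not all have the same order.

The constant $C$ cannot be omitted [L1]. The next example adapts an idea of Autissier, Chambert-Loir and Gasbarri [ACG].

**Proposition 2.5.** *Let $X=(\mathbb P^1)^n$, let $D$ be the sum of the pull-backs of $[0]+[1]+[\infty]$, and let $A=K_X+D$. Then in Corollary 2.4 one must have $\max\{1,C\}\ge(1-\epsilon)n$.*

*Proof.* Let $\lambda$ be the modular function of level $2$. The curves
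$$\tau\mapsto(\lambda(\tau),\lambda(g_2\tau),\dots,\lambda(g_n\tau)),\qquad g_i\in GL_2^+(\mathbb Q),$$
are algebraic, and their union is dense. Choose one that is not contained in $Z$. It is the image of a modular curve on which the $n$ coordinates are finite étale maps to $\mathbb P^1\setminus\{0,1,\infty\}$. By Euler characteristics, these maps have equal degrees.

Let $P$ be a point of this curve with first coordinate $2^j$, and let $E=k_0(P)$. Then $h_A(P)\sim nj\log2$. Outside a fixed finite set of primes, $E$ is tamely ramified, and both the ramification and the intersections with $D$ lie over divisors of $2^j-1$. Hence $N^{(1)}_E(D,P)+d(E)\le j\log2+O(1)$. Now let $j\to\infty$. ∎

Theorem 2.2 falls short of the uniform conjecture contemplated in [L1] in two respects. We do not show that $C=\dim X$ is admissible, and our constant depends on $X$, $D$, $A$ and $\epsilon$. Nor do we show that $\beta$ is bounded. The proof is not effective.

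By Kodaira's lemma and [V2, Lemma 3.2], it suffices to prove the theorem when $A$ is ample and $D$ has simple normal crossings. We assume this from now on.

## §3. Witt jets

Witt jets go back to Greenberg and Buium [B]. Their use for inequalities of the present kind is due to [O, §§13–14], where they are used to bound degrees of curves and to confine exceptional curves to hypersurfaces of bounded degree. We know that argument only from its description in [GHX1] and [GHX2], so we prove everything that we need. No priority is claimed for this method.

Let $\kappa_0=\overline{\mathbb F}_p$, and let $\Lambda$ be its ring of Witt vectors. Fix $r\ge1$. For a $\kappa_0$-algebra $R$, let $W(R)$ be the ring of truncated Witt vectors $(a_0,\dots,a_r)=\sum\mathsf V^j[a_j]$. We use two standard facts. First, the $j$-th component of a sum or difference is isobaric of weight $p^j$, when $l$-th components have weight $p^l$. Second,
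$$\mathsf V^i[a]\,\mathsf V^j[b]=\mathsf V^{i+j}[a^{p^j}b^{p^i}].$$
These give the following lemma.

**Lemma 3.1.** *Let $\deg:R\to\mathbb R\cup\{-\infty\}$ be nonpositive on $\kappa_0$, with $\deg ab\le\deg a+\deg b$ and $\deg(a+b)\le\max\{\deg a,\deg b\}$. Then the vectors with $\deg a_j\le jp^j$ for all $j$ form a $\Lambda$-subalgebra of $W(R)$.* ∎

Let $Y$ be smooth over $\Lambda$ of relative dimension $n$, with special fiber $Y_0$. A **chart** is an affine open set $U$ with étale coordinates $x_1,\dots,x_n$. A point $P\in U(W(R))$ amounts to a point $P_0\in U_0(R)$ together with the components $x_{ij}$, $1\le j\le r$, of the vectors $x_i(P)$. We call $j$ the **level** of $x_{ij}$. We give $x_{ij}$ **degree** $jp^j$ and **weight** $p^j$.

Let $\iota:\mathcal O(U)\to W(\mathcal O(U_0))$ be the lift of the reduction map with $\iota(x_i)=[x_i]$. For $g\in\mathcal O(U)$, Taylor's formula expresses $g(P)$ as a polynomial over $\iota(\mathcal O(U))$ in the vectors $\sum_{j\ge1}\mathsf V^j[x_{ij}]$. By Lemma 3.1, its $j$-th component $g_j\in\mathcal O(U_0)[x_{il}]$ has degree at most $jp^j$. For $j\ge1$,
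$$g_j=\sum_i(\partial g/\partial x_i)^{p^j}x_{ij}+(\text{a polynomial in variables of level}<j).\tag{3.2}$$

Hence the polynomials of degree at most $m$ glue to a vector bundle $\mathcal E_m$ on $Y_0$. Order the monomials lexicographically by $(m_r,\dots,m_1)$, where $m_j$ is the number of factors of level $j$. By (3.2), this filters $\mathcal E_m$ with quotients
$$\bigotimes_{j=1}^r\operatorname{Sym}^{m_j}(\mathrm{Fr}^{j*}\Omega_{Y_0}),\qquad\sum jp^jm_j\le m.\tag{3.3}$$

Let $\kappa\supseteq\kappa_0$ be a field, let $P\in Y(W(\kappa))$, and let $\sigma$ be a nonzero section of $\mathcal E_m\otimes L$, where $L$ is a line sheaf. In a chart, let $P+\xi$ be the formal point with coordinates $x_i(P)+(\xi_{i0},\dots,\xi_{ir})$, and give $\xi_{ij}$ weight $p^j$. The **index** $\operatorname{ind}_P\sigma$ is the least weight of a monomial in $\sigma(P+\xi)\in\kappa[[\xi_{ij}]]$.

This does not depend on the chart. Indeed, let $\mathfrak a_c$ be the ideal of vectors whose $j$-th component has only terms of weight at least $cp^j$, for all $j$. Then $\mathfrak a_1^2\subseteq\mathfrak a_2$, so a change of chart acts linearly on $\xi$ modulo $\mathfrak a_2$. Up to terms of higher weight, it therefore acts on the $\xi_{ij}$ by an isobaric substitution of the triangular shape (3.2).

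For the same reason, the lexicographically highest part of the terms of least weight is a well-defined nonzero element of the fiber at $P_0$ of
$$L\otimes\bigotimes_{j=0}^r\operatorname{Sym}^{b_j}(\mathrm{Fr}^{j*}\Omega_{Y_0}),\qquad\sum p^jb_j=\operatorname{ind}_P\sigma.\tag{3.4}$$
We call it the **leading term** of $\sigma$ at $P$.

The next lemma follows the pattern of Philippon's zero estimate and Faltings' product theorem.

**Lemma 3.5.** *Given $n,r$ and $0<\eta\le1$, there is a constant $b$ with the following property for all $p>b$. Let $\Phi\in\kappa_0[x_{ij}:1\le i\le n,\ 0\le j\le r]$ be nonzero and of weight at most $N$, where $N>0$. If $P\in W(\kappa)^n$ and $\operatorname{ind}_P\Phi\ge\eta N$, then $P_0$ lies on a hypersurface of degree at most $b$ defined over $\kappa_0$.*

*Proof.* Let $G=W^n$, an algebraic group of dimension $q=n(r+1)$, and let $\tau=\eta N/(q+1)$. Write $\Phi(x+\xi)=\sum\Phi_\gamma(x)\xi^\gamma$, using the group law of $G$. Each $\Phi_\gamma$ has weight at most $N$.

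For $1\le l\le q+1$, the locus where $\Phi$ has index at least $l\tau$ is a proper closed subset containing $P$. Choose nested irreducible components of these loci through $P$. Two consecutive ones coincide, say for $l$ and $l+1$; call this variety $T$. Let $J$ be the ideal generated by the $\Phi_\gamma$ with $\xi^\gamma$ of weight less than $l\tau$. Then $T$ is a component of the zero set of $J$. By associativity, the elements of $J$ have index at least $\tau$ at each point of $T$. Let $\mu$ be the length of $\mathcal O_{G,T}/J$.

Choose a transcendence basis of $\kappa_0(T)$ among the coordinates, taking as many as possible of level $0$, then of level $1$, and so on. Let $I$ be the set of remaining coordinates, and let $\Delta$ be the degree of $\kappa_0(T)$ over the field generated by the basis. Bézout's theorem on $(\mathbb P^1)^I$ over that field gives
$$\mu\Delta\le q!\prod_{(i,j)\in I}N/p^j.$$

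Let $Q\in T$ be general. Use translation to regard the tangent space $\mathfrak t$ of $T$ at $Q$ as a subspace of $\operatorname{Lie}G$. Choose a set $I'$ of coordinate directions spanning a complement to $\mathfrak t$, again taking the lowest levels first. The scheme defined by $J$ is Cohen–Macaulay at $Q$. Its intersection with the translate by $Q$ of the coordinate subspace $\mathbb A^{I'}$ therefore has length $\mu$ at $Q$. Counting monomials of weight less than $\tau$ gives
$$\mu\ge\prod_{(i,j)\in I'}\tau/(qp^j).$$

Let $c_j$ and $c'_j$ be the numbers of elements of level at most $j$ in $I$ and $I'$. Let $\pi_j$ be the truncation homomorphism to levels at most $j$, and let $\mathfrak g_j\subseteq\operatorname{Lie}G$ be spanned by the directions of those levels. Since $d\pi_j$ is injective on $\mathfrak g_j$,
$$c'_j=n(j+1)-\dim(\mathfrak t\cap\mathfrak g_j)\ge n(j+1)-\dim\pi_j(T)=c_j .$$
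The two bounds on $\mu$ give
$$\Delta\,p^{\sum_{j<r}(c'_j-c_j)}\le b_0:=q!\,(q(q+1)/\eta)^q.$$
If $p>b_0$, then $\Delta\le b_0$ and $c'_0=c_0$.

Suppose that $c_0=0$, and let $\partial_{ij}$ be the invariant vector fields corresponding to the coordinate directions. Then all $\partial_{i0}$ are tangent to $T$. We claim that $\partial_{ij}^p=\partial_{i,j+1}$ for $j<r$. By weights, the left side is a multiple of the right side. The factor can be computed on a subquotient of length two, where $(\partial/\partial x_0-x_0^{p-1}\partial/\partial x_1)^p=\partial/\partial x_1$. Thus all $\partial_{ij}$ are tangent to $T$, which contradicts $T\ne G$.

Hence the coordinates of level $0$ are algebraically dependent on $T$. Take a minimal dependent subset. The basis above can be chosen to contain all elements of this subset except any given one. So the irreducible relation among them has degree at most $b_0$ in each variable, and $b=nb_0$ suffices. ∎

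We also need a supply of Witt points with few poles.

**Lemma 3.6.** *Let $V$ be smooth over $\Lambda$, and let $\Gamma\to V_0$ be a morphism from a smooth projective curve. Suppose that $T_{V_0}|_\Gamma$ is generically spanned by line subsheaves of degree $>-\theta$, where $\theta$ is a positive integer. Fix $y_0\in\Gamma(\kappa_0)$, and let $\kappa$ be the perfect closure of $\kappa_0(\Gamma)$.*

*Then the generic point of $\Gamma$ lifts to a point $P\in V(W(\kappa))$ with the following property. If $g$ is regular on $V$ near the image of $y\in\Gamma$, then the $j$-th component of $g(P)$ is regular at $y$ if $y\ne y_0$, and has a pole of order at most $jp^j\theta$ if $y=y_0$.*

*Proof.* By Lemma 3.1, the Witt vectors of length $j+1$ satisfying these bounds form a sheaf of $\Lambda$-algebras $\mathcal A_j$ on $\Gamma$. The sheaf $\mathcal A_0$ is the perfection of $\mathcal O_\Gamma$. For $j\ge1$, the kernel of $\mathcal A_j\to\mathcal A_{j-1}$ has square zero, and $a\mapsto\mathsf V^j[a^{p^j}]$ identifies it with $\mathcal A_0(j\theta y_0)$.

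Since $V$ is smooth, the obstruction to extending a morphism $(\Gamma,\mathcal A_{j-1})\to V$ to $(\Gamma,\mathcal A_j)$ lies in
$$\varinjlim_l H^1\bigl(\Gamma,\mathrm{Fr}^{l*}(T_{V_0}|_\Gamma(j\theta y_0))\bigr).$$
This group is zero, because $T_{V_0}|_\Gamma(j\theta y_0)$ is generically spanned by line subsheaves of positive degree. ∎

## §4. A geometric inequality

In this section varieties are over $\overline{\mathbb Q}$, and no diophantine input is used.

**Theorem 4.1.** *Let $X$ be smooth and projective, let $A$ be ample, and let $\epsilon>0$. There are a proper closed subset $Z\subset X$ and a constant $C$ with the following property. If $\phi:V\to X$ is a morphism from a smooth projective variety with $\phi(V)\not\subseteq Z$, and $\alpha$ is a $\delta$-bounded class on $V$, then*
$$\phi^*K_X\cdot\alpha\le C\delta+\epsilon\,\phi^*A\cdot\alpha .$$

When $V$ is a curve, this bounds its canonical degree in terms of its genus, as does the geometric inequality of [O, §14]. For the application, $V$ will be the closure of a sequence of points, so its dimension and degree must be arbitrary.

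The plan is as follows. We construct a section of $\mathcal E_m$ twisted by nearly a negative multiple of the canonical sheaf, and evaluate it along a curve representing $\alpha$. Lemma 3.5 shows that the index is small, unless the curve lies on a divisor of bounded degree. To deal with such divisors, we work in families.

**Proposition 4.2.** *Consider a smooth projective family of varieties of dimension $n\ge1$ over a variety $S$, with a relatively very ample line sheaf $A$, and let $\epsilon>0$. There are a dense open set $S^\circ\subseteq S$ and constants $C,b$ with the following property.*

*Let $Y$ be a fiber over $S^\circ$, and let $\Gamma\to V\to Y$ be morphisms, with $V$ smooth and $\Gamma$ a smooth projective curve. Suppose that no member of $|bA|$ contains the image of $\Gamma$. Suppose also that $T_V|_\Gamma$ is generically spanned by line subsheaves of degree $>-\theta$, where $\theta$ is a positive integer. Then*
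$$K_Y\cdot\Gamma\le C\theta+\epsilon A\cdot\Gamma .$$

*Proof.* On the generic fiber $Y$, choose the following data.

1. A birational morphism $\pi:Y'\to Y$, with $Y'$ smooth and projective, and a filtration of $\pi^*\Omega_Y$ with line sheaf quotients $L_1,\dots,L_n$.
2. A smooth very ample divisor $H$ on $Y'$ such that all $H\pm L_i$ are very ample, and a nonzero section of $c_1\pi^*A-H$ for some $c_1>0$.
3. An embedding of $\Omega_Y$ as a subbundle of a sum of copies of $c_2A$, for some $c_2>0$.
4. A finite map $\rho:Y\to\mathbb P^n$ with $\rho^*\mathcal O(1)=A$, and a nonempty principal open set $O\subseteq\mathbb A^n$ over which $\rho$ is étale, with trivializations of $K_Y$ and $A$ on $U=\rho^{-1}(O)$.
5. A finite cover by charts.

Spread these data out over a base of finite type over $\mathbb Z$; this determines $S^\circ$. In the next two steps, $Y$ is the fiber over any $\Lambda$-point of that base. The constants do not depend on the point or on $p$.

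*Construction of a section.* The averaging used here is that of Demailly [D] and Cadorel [C]. Fix a rational number $\epsilon_0>0$ with $4c_1\epsilon_0\le\epsilon$, and put
$$M=\frac{m}{nr+1}\sum_{j=1}^r\frac1j .$$
Here $m$ will be large and divisible, depending on $p$ and $Y$. By (3.3), the bundle $\pi^*\mathcal E_m\otimes(2\epsilon_0MH-M\pi^*K_Y)$ on $Y'_0$ has a filtration with one line sheaf quotient
$$N=2\epsilon_0MH+\sum_i(w_i-M)L_i,\qquad w_i=\sum_jp^jm_{ij},$$
for each array $(m_{ij})$ of nonnegative integers with $\sum jp^jm_{ij}\le m$. Let $a=\sum|w_i-M|$.

If $a\le\epsilon_0M$, then $N-\epsilon_0MH$ is globally generated. In that case $h^0(N)\ge(\epsilon_0M)^n/n!$, and $h^1(N)=0$ by Fujita's vanishing theorem. In all cases $h^1(N+aH)=0$ by the same theorem. Also $(2\epsilon_0M+2a)H-(N+lH)$ is globally generated for $0\le l\le a$. Restricting $a$ times to $H$ gives
$$h^1(N)\le2(H^n)\,a\,(2\epsilon_0M+2a)^{n-1}.$$

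As $m\to\infty$, the arrays $(jp^jm_{ij}/m)$ become equidistributed in the standard simplex of dimension $nr$. A uniformly distributed point of that simplex has coordinates $E_{ij}/E$, where $E$ is a sum of $nr+1$ independent exponential variables of mean one, including the $E_{ij}$. The limiting distribution of $w_i/M$ is thus that of
$$\frac{\sum_jE_{ij}/j}{\sum_j1/j}\cdot\frac{nr+1}{E}.$$
This distribution is independent of $p$. As $r\to\infty$, both factors tend to $1$ in every $L^q$; for the first factor, note that $\sum_j(E_{ij}-1)/j$ has bounded moments.

We can therefore fix $r$, independently of $p$, so that $\sum h^0(N)>\sum h^1(N)$ for large $m$. The filtered bundle then has a nonzero section. By (2), we obtain
$$0\ne\sigma\in H^0\bigl(Y_0,\ \mathcal E_m\otimes(2c_1\epsilon_0MA-MK_Y)\bigr).$$

*Bounding the index.* Write $\sigma$ on $U$, using the coordinates $x_i$ of $\mathbb A^n$. We claim that its coefficients have poles of order $O(m)$ along the complement of $U$, uniformly in $p$.

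On one of the charts in (5), with coordinates $x'$, write $x_i=g_i/g$ with $g_i$ and $g$ regular. The geometric series shows that $[g]^{r+1}x_i(P)$ has components that are regular polynomials in the $x'_{lj}$. So $x_{ij}$ has denominator $g^{(r+1)p^j}$. By (3.2), we can solve for the $x'_{ij}$ level by level, dividing at level $j$ by the $p^j$-th power of the Jacobian. The monomials occurring at level $j$ have weight at most $rp^j$. By induction, $x'_{ij}$ is a polynomial in the $x_{il}$ whose coefficients have poles of order $O(p^j)$. The monomials of $\sigma$ have weight at most $m$, so the claim follows.

Take the norm of $\sigma$ from $U$ to $O$, and clear denominators. We obtain a nonzero polynomial $\Phi$ on $W^n$ of weight $O(m)$. Over $O$, its pull-back is a multiple of $\sigma$. Hence $\operatorname{ind}_{\rho(P)}\Phi\ge\operatorname{ind}_P\sigma$ if $P_0\in U$. By Lemma 3.5 there is a constant $b$ such that, for $p>b$,
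$$\operatorname{ind}_P\sigma\le\epsilon M/(2c_2)\tag{4.2.1}$$
unless $P_0$ lies on a member of $|bA|$ defined over $\kappa_0$.

*The degree inequality.* Now let $\Gamma\to V\to Y$ be as in the statement. These data are defined over a number field. Reduce them at an unramified prime so large that all the hypotheses persist, including the injectivity of $H^0(Y,bA)\to H^0(\Gamma,bA)$. Let $P\in Y(W(\kappa))$ be the image of the point given by Lemma 3.6. Then (4.2.1) holds.

In any chart, the components of $x_i(P+\xi)$ satisfy the same bounds on poles as those of $x_i(P)$, by Lemma 3.1. Thus the leading term of $\sigma$ at $P$ has a pole of order at most $m\theta$ at $y_0$, and no other poles. By (3.4) and (3), it gives a nonzero section of
$$(2c_1\epsilon_0M+c_2\operatorname{ind}_P\sigma)A-MK_Y+m\theta y_0$$
on a purely inseparable cover of $\Gamma$. This line sheaf therefore has nonnegative degree. The proposition follows, with $C=m/M$. ∎

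**Lemma 4.3.** *Let $\alpha\ne0$ be a $\delta$-bounded class on a smooth projective variety $V$. Fix a linear system on $V$, a norm on $N_1(V)_{\mathbb R}$, and $\eta>0$. There are a smooth projective curve $\Gamma\to V$, not mapping into any member of the system, a real number $t>0$, and an integer $\theta>0$ such that*
$$\|t[\Gamma]-\alpha\|<\eta,\qquad t\theta<\delta+\eta,$$
*and $T_V|_\Gamma$ is generically spanned by line subsheaves of degree $>-\theta$.*

*Proof.* If $V$ is a curve, take a cover of large degree. Otherwise, let $\Pi$ be the fiber product over $V$ of $\dim V$ copies of the bundle of lines in $T_V$. Let $-\zeta_j\subset T_V|_\Pi$ be the tautological lines. Extend $\alpha$ to a class $\alpha'$ on $\Pi$ by setting $\zeta_j\cdot\alpha'=\delta$.

An effective divisor on $\Pi$ has class $\sum a_j\zeta_j-L$ with $a_j\ge0$, and it gives a nonzero map $L\to\Omega_V^{\otimes\sum a_j}$. So $\alpha'$ is movable. By Lehmann and Xiao [LX], every interior class of the movable cone is a positive product $\langle L^{\dim\Pi-1}\rangle$ of a big class. Hence $\alpha'$ is a limit of positive multiples of images of complete intersection curves, each cut out by a very ample linear system on a smooth modification of $\Pi$.

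Take for $\Gamma$ such a curve, of high degree and passing through many general points. It then lies in no member of the given system, the tautological lines generically span $T_V|_\Gamma$, and $t$ is as small as we wish. Let $\theta$ be the least positive integer exceeding all $\zeta_j\cdot\Gamma$. ∎

*Proof of Theorem 4.1.* If the theorem is false, there are $(V_i,\phi_i,\alpha_i,\delta_i)$ violating the inequality with $C=i$, such that the images $X_i=\phi_i(V_i)$ form a generic sequence in $X$. Let $n\ge1$ be least such that infinitely many $X_i$ lie in $n$-dimensional subvarieties of bounded degree.

Use Chow varieties and resolution of singularities, and pass to a subsequence. We obtain a smooth projective family $\mathcal Y\to S$, a morphism $\psi:\mathcal Y\to X$, and a generic sequence in $S$ whose fibers $Y_i$ map birationally onto these subvarieties. The map $\psi$ is dominant, since $(X_i)$ is generic.

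Let $A'$ be relatively very ample on $\mathcal Y$. On a general fiber $Y$, the divisor $c\psi^*A-A'$ is effective for a fixed $c$. So is $K_Y-\psi^*K_X$: take the determinant of $d\psi$ on the extension of $T_Y$ by $\dim X-n$ suitable tangent directions of $S$. Apply Proposition 4.2 with $A'$ and $\epsilon/c$. Enlarge $b$ so that each of these two divisors lies in a member of $|bA'|$.

By the minimality of $n$, for large $i$ the map $\phi_i$ lifts to a rational map $V_i\dashrightarrow Y_i$ whose image lies in no member of $|bA'|$. After modifying $V_i$ and pulling back $\alpha_i$, we may assume that this map is a morphism. For $\Gamma$ as in Lemma 4.3, we obtain
$$K_X\cdot\Gamma\le K_{Y_i}\cdot\Gamma\le C\theta+\epsilon A\cdot\Gamma .$$
Multiply by $t$ and let $\eta\to0$. For $i>C$ this contradicts the choice of $\alpha_i$. ∎

## §5. The case of the empty divisor

To use Theorem 4.1, we must pass from a bound on the canonical class to a bound on all tensors. The following lemma does this. The degrees of its fields need not be bounded.

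**Lemma 5.1.** *Let $V$ be smooth and projective, let $H$ be ample, and let $\delta\ge0$. Let $P_i\in V(k_i)$ be a generic sequence with $h_H(P_i)\to\infty$ and class $\alpha$. Suppose that*
$$h_{K_{V'}+D'}(g(P_i))\le N^{(1)}_{k_i}(D',g(P_i))+(\delta+o(1))\,h_H(P_i)\tag{5.1.1}$$
*for every dominant rational map $g$ from $V$ to a smooth projective variety $V'$ and every simple normal crossings divisor $D'$ on $V'$. Then $\alpha$ is $\delta$-bounded.*

*Proof.* Slopes with respect to a movable class admit Harder–Narasimhan filtrations, and $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products [GKP]. It therefore suffices to show that $\mu_{\max}(\Omega_V)\le\delta$.

Let $\mathcal F\subseteq T_V$ be the part of the filtration with positive slopes. We may assume that $\mathcal F\ne T_V$. The bracket $\wedge^2\mathcal F\to T_V/\mathcal F$ vanishes by slopes, so $\mathcal F$ is a foliation. By Campana and Păun [CP, Theorem 1.1], a foliation with $\mu_{\min}>0$ has algebraic leaves. Thus $\mathcal F$ is generically the kernel of $dg$ for a dominant rational map $g:V\dashrightarrow V'$. (If $\mathcal F=0$, take the identity.) The sheaf $\mathcal N=(T_V/\mathcal F)^\vee$ has nonnegative slopes, so
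$$\mu_{\max}(\Omega_V)\le\det\mathcal N\cdot\alpha .$$

By weak toroidalization [ADK], after birational modifications $g$ becomes a toroidal morphism $(\widetilde V,\widetilde D)\to(V',D')$ of smooth projective varieties with simple normal crossings boundaries. Then $g^*\Omega_{V'}(\log D')$ is a subbundle of $\Omega_{\widetilde V}(\log\widetilde D)$. A local generator of its determinant has nonzero residue along each component of $g^{-1}(D')$.

The pull-back of $\det\mathcal N$ maps into this determinant, and its image consists of regular forms. The map therefore vanishes along $g^{-1}(D')$. Consequently, for large $i$,
$$h_{\det\mathcal N}(P_i)\le h_{K_{V'}+D'}(g(P_i))-h_{(g^*D')_{\rm red}}(P_i)+O(1).$$
By (5.1.1) and (1.1), the right side is at most $(\delta+o(1))h_H(P_i)$. ∎

**Proposition 5.2.** *Theorem 2.2 holds if $D=0$ and $s=1$.*

*Proof.* Take $Z$ and $C\ge1$ from Theorem 4.1, applied with $\epsilon/2$. If the assertion fails, there are fields $k_i$ of bounded degree and points $P_i\in X(k_i)\setminus Z$ with
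$$h_{K_X}(P_i)-C\,d(k_i)-\epsilon h_A(P_i)\to\infty .$$
In particular, $h_A(P_i)\to\infty$ and $d(k_i)\ll h_A(P_i)$.

After passing to a subsequence, the $P_i$ are generic in a subvariety not contained in $Z$. Lift them to a resolution $V$ of it, let $\alpha$ be their class, and assume that $d(k_i)/h_H(P_i)\to\delta$. Since the degrees are bounded, Theorem 2.1 gives (5.1.1). So $\alpha$ is $\delta$-bounded, and
$$C\delta+\epsilon A\cdot\alpha\le K_X\cdot\alpha\le C\delta+\tfrac\epsilon2A\cdot\alpha .$$
But $A$ is big on $V$, so $A\cdot\alpha>0$. This is a contradiction. ∎

## §6. Truncated counting functions

We now convert multiplicities along a divisor into canonical height, by adjoining three coordinates and blowing up. Adjoining variables that record multiplicities is an idea from [V3]. Here the construction must not depend on the field or on its degree.

Let $Y$ be smooth and projective of dimension $n$, let $B$ be a simple normal crossings divisor on $Y$, and let $e\ge2$ be an integer. For $Q\in Y(k)\setminus B$, write $\lambda_v=\lambda_B(Q,v)$.

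**Lemma 6.1.** *Let $G$ be a nonzero polynomial in three variables, of degree less than $J$. There are $u,a,t\in k^\times$, with $u$ and $a$ integral and $G(u,a,t)\ne0$, such that:*

*(i) $v(u)\ge\ell_v$ at each finite $v$ with $\lambda_v>0$, and $h(u)\le N^{(1)}_k(B,Q)+\frac12d(k)+O(1)$;*

*(ii) $e\,v(a)\ge\lambda_v$ at each finite $v$ with $\lambda_v>e\ell_v$;*

*(iii) $e\,v(t)\ge\lambda_v+\log^+|u|_v$ at each archimedean $v$;*

*(iv) $h(a)$ and $h(t)$ are at most $\frac3eh_B(Q)+d(k)+O(1)$.*

*The constants depend on $G$ only through $J$.*

*Proof.* Let $\mathfrak a$ be an integral ideal, and let $\tau_v\ge0$ be given at the archimedean places. By Minkowski's theorem, $\mathfrak a$ has a nonzero element $x$ with $\log|x|_v\le\rho-\tau_v$ at those places, where
$$\rho=\frac{\log N\mathfrak a}{[k:\mathbb Q]}+\int\tau+\frac{d(k)}2 .$$

Obtain $u$ by taking $\tau=0$ and letting $\mathfrak a$ be the product of the primes with $\lambda_v>0$. Obtain $a$ by taking $\tau_v=(\lambda_v+\log^+|Ju|_v)/e$ and letting $\mathfrak a$ have exponent $\lceil\lambda_v/e\ell_v\rceil$ at the primes with $\lambda_v>e\ell_v$. With this second value of $\rho$, put $t=a/\lceil\exp\rho\rceil$. Then (i)–(iv) hold.

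They continue to hold for $(j_1u,j_2a,t/j_3)$ with integers $1\le j_i\le J$. The polynomial $G$ cannot vanish at all of these triples. ∎

Put $R=h(a)+h(t)+d(k)$. By (iv) and (i),
$$R\le\tfrac6eh_B(Q)+3d(k)+O(1),\qquad\int_{v\nmid\infty,\ \lambda_v>0}(v(u)-\ell_v)\le\tfrac12d(k)+O(1).\tag{6.2}$$

Fix a finite cover of $Y$ by coordinate systems $y_1,\dots,y_n$, in each of which $B$ has the equation $y_1\cdots y_l=0$ for some $l$. For each $v$, use a system in which $Q$ lies in a fixed $v$-adically bounded subset. Then $\lambda_v=\sum_{i\le l}v(y_i)+O_v(1)$. Put
$$x=\begin{cases}u&\text{if $v$ is finite and }0<\lambda_v\le e\ell_v,\\ a&\text{if $v$ is finite and }\lambda_v>e\ell_v,\\ t&\text{if $v$ is archimedean.}\end{cases}$$
At these places, division with remainder gives integers $0\le j_i\le e$ such that the functions $z_i=y_i/x^{j_i}$, $i\le l$, satisfy
$$-O_v(1)\le v(z_i)\le v(x)+O_v(1).\tag{6.3}$$
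If $x=u$, the upper bound can be improved to $v(u)-\ell_v+O_v(1)$. If $v$ is archimedean and $|u|_v>1$, there is likewise $0\le j_0\le e$ such that $z_0=1/(ut^{j_0})$ satisfies (6.3).

Regard $u,a,t$ also as coordinates on $(\mathbb P^1)^3$. Let $Y_1\to Y\times(\mathbb P^1)^3$ be a smooth projective modification on which the finitely many possible functions $y_i$ and $z_i$ are morphisms to $\mathbb P^1$. Let $Q_1$ be the lift of $(Q,u,a,t)$, and fix an adelic metric on $\Omega_{Y_1}$. If one of these functions, or one of $u^{\pm1},a^{\pm1},t^{\pm1}$, is bounded at $(Q_1,v)$, then its differential is bounded there.

A proper closed subset of $Y_1$, or of a further modification, lies over the zero set of a polynomial in $u,a,t$ with coefficients on $Y$. By Lemma 6.1, *we can therefore keep $Q_1$ outside any fixed proper closed subset, provided $Q$ lies outside a proper closed subset of $Y$.* In particular, if $H$ and $H_1$ are ample on $Y$ and on the modification, we may assume that
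$$h_{H_1}(Q_1)\le c\,(h_H(Q)+d(k))+O(1)\tag{6.4}$$
for a constant $c$ depending on the modification.

**Proposition 6.5.** *Theorem 2.2 holds if $s=1$.*

*Proof.* Take $(Y,B)=(X,D)$. Let $\Delta$ be the relative canonical divisor of $Y_1\to Y\times(\mathbb P^1)^3$.

At each place, take the wedge product of the $dy_i$ and of the differentials of $u^{\pm1},a^{\pm1},t^{\pm1}$. Choose the exponent $+1$ if the absolute value is at most $1$, and $-1$ otherwise. Replacing $y_i$ by $z_i$ for $i\le l$, and $1/u$ by $z_0$ when $z_0$ is defined, divides this form by $x^{\sum j_i}$. The new form is bounded on $Y_1$. Hence
$$\lambda_\Delta(Q_1,v)\ge\sum j_i\,v(x)-O_v(1).$$

Since $u$ is integral, $h(u)$ is the integral of $\log^+|u|_v$ over the archimedean places. Integrating, and using (6.2) and (6.3), we find
$$h_\Delta(Q_1)\ge h_D(Q)+h(u)-(n+1)R-O(1).$$
The canonical sheaf of $(\mathbb P^1)^3$ contributes $-2h(u)-2h(a)-2h(t)$. Therefore
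$$h_{K_X+D}(Q)\le h_{K_{Y_1}}(Q_1)+h(u)+(n+3)R+O(1).$$

First choose $e$ so large that $6(n+3)h_D/e\le\frac\epsilon2h_A+O(1)$. This fixes $Y_1$. Then apply Proposition 5.2 to $Y_1$, with $\epsilon/2c$ in place of $\epsilon$, where $c$ is as in (6.4) with $H=A$. The result follows from (6.2), (6.4) and Lemma 6.1(i). ∎

## §7. The relative discriminant

It remains to treat $s>1$, keeping the coefficient $1$ in front of $d(k(P))$. We first extend Proposition 5.2 to arbitrary tensors.

**Proposition 7.1.** *Let $Y$ be smooth and projective, let $H$ be ample, let $L\to\Omega_Y^{\otimes q}$ be a nonzero map from a line sheaf, and let $\epsilon>0$. There are a proper closed subset $Z$ and a constant $C$ such that*
$$h_L(Q)\le C\,d(k)+\epsilon h_H(Q)+O^*(1)$$
*for all $k$ and all $Q\in Y(k)\setminus Z$.*

*Proof.* Up to isomorphism, Proposition 6.5 has only countably many instances with $\epsilon$ rational. Let $\beta_j([k:\mathbb Q])\ge0$ bound the term $O^*(1)$ in the $j$-th instance.

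If the assertion is false, there is a generic sequence $Q_i\in Y(k_i)$ with
$$h_L(Q_i)>\epsilon h_H(Q_i)+i\Bigl(1+d(k_i)+\sum_{j\le i}\beta_j([k_i:\mathbb Q])\Bigr).$$
Since $h_L\ll h_H+O(1)$, the heights tend to infinity. Moreover, $d(k_i)$ and each $\beta_j([k_i:\mathbb Q])$ are $o(h_H(Q_i))$. Proposition 6.5 now gives (5.1.1) with $\delta=0$. By Lemma 5.1, the class $\alpha$ of a subsequence satisfies $L\cdot\alpha\le0$. But $L\cdot\alpha\ge\epsilon$. ∎

**Lemma 7.2.** *Let $(Y,B)$ be as in Section 6, and let $H$ be ample on $Y$. Let $\pi:Y'\to Y$ be finite of degree $s$ and étale outside $B$, with $Y'$ normal and integral. Let $f:Y'\to X$ be a dominant morphism with $f^{-1}(D)\subseteq\pi^{-1}(B)$, and let $\epsilon>0$.*

*There are a proper closed subset of $Y$ and a constant $C$ with the following property. Suppose that $Q\in Y(k)$ lies outside this subset and that $\pi^{-1}(Q)=\operatorname{Spec}E$ for a field $E$. Then the point $P=f(\pi^{-1}(Q))$ satisfies*
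$$h_{K_X+D}(P)\le N_E^{(1)}(D,P)+d(E)+C\,d(k)+\epsilon h_H(Q)+O^*(1).$$

*Proof.* Let $\nu=\dim X$. Pull-back of forms gives a nonzero map
$$f^*(K_X+D)\to\pi^*\Omega_Y^\nu(\log B).$$
Indeed, $\pi$ is log étale in codimension one, and $Y'$ is normal. Multiplying the $s$ conjugates gives a nonzero map
$$\tau:L\to\operatorname{Sym}^s\Omega^\nu_Y(\log B),$$
where $L$ is the norm of $f^*(K_X+D)$. We have $h_L(Q)=s\,h_{K_X+D}(P)+O(1)$.

Form $Y_1$ and $Q_1$ as in Section 6, and regard $\tau$ as a rational map to $\operatorname{Sym}^s\Omega^\nu_{Y_1}$. On a smooth modification $Y_2$ of $Y_1$, its image spans a line subbundle $L_2$ of the pull-back of that bundle. Then
$$h_L(Q)=h_{L_2}(Q_1)+\int\log\|\tau(Q_1)\|_v+O(1),\tag{7.2.1}$$
where the norm is taken on $Y_1$. Since $L_2$ maps nontrivially to $\Omega_{Y_2}^{\otimes s\nu}$, Proposition 7.1 applies to the first term on the right. We now estimate the integral.

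At finite places with $\lambda_v=0$, the integrand is at most $O_v(1)$. At the other places,
$$dy_i/y_i=dz_i/z_i+j_i\,dx/x .$$
By (6.3), the integrand there is at most $s\nu\,v(x)+O_v(1)$.

Call $v$ *good* if $x=u$, if $v(u)=\ell_v$, and if $v$ lies outside a fixed finite set of rational primes. This set is to contain the primes $\le s$ and the primes of bad reduction of all the data. Note that $v(u)>\ell_v$ implies $v(u)\le2(v(u)-\ell_v)$. So by (6.2), the places that are not good contribute at most $s\nu R+O(1)$.

Let $v$ be good. Then $u$ is a uniformizer and the $z_i(Q_1)$ are units. Let $\mathcal O$ be the completed maximal unramified extension of the valuation ring of $k_v$, and let $\mathcal R=\mathcal O[[U,T_1,\dots,T_n]]$. Map $\operatorname{Spec}\mathcal R$ to the model of $Y$ by
$$y_i=U^{j_i}(z_i(Q_1)+T_i)\quad(i\le l),\qquad y_i=y_i(Q)+T_i\quad(i>l).$$
The point $U=u$, $T=0$ maps to $Q$, and the inverse image of $B$ is supported on $U=0$.

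By Abhyankar's lemma, the normalized pull-back of $Y'$ is a disjoint union of covers $\operatorname{Spec}\mathcal R[U^{1/e_w}]$. Setting $U=u$ and $T=0$ shows that $e_w$ is the ramification index of the corresponding place $w\mid v$ of $E$. On such a cover, a generator of $K_X+D$ pulls back to a form with at most a logarithmic pole along $U^{1/e_w}=0$. The form is regular if $\lambda_D(P,w)=0$.

Express this form in terms of $dU$ and the $dT_i$, which have norm at most $1$ at $Q_1$. The logarithm of its norm is at most $\ell_v$ in general, and at most $(1-1/e_w)\ell_v=\ell_v-\ell_w$ if $\lambda_D(P,w)=0$. Sum over the $s$ conjugates and over $v$. By (1.2),
$$\frac1s\int\log\|\tau(Q_1)\|_v\le d(E)-d(k)+N^{(1)}_E(D,P)+\nu R+O(1).$$

As before, choose $e$ large, and then apply Proposition 7.1 on $Y_2$ with a sufficiently small $\epsilon$. The lemma follows from (7.2.1), (6.2) and (6.4). ∎

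*Proof of Theorem 2.2.* It suffices to treat points with $[k(P):k]$ exactly $s$. The conjugates of such a point form a $k$-rational point $Q$ of $\operatorname{Sym}^sX$. We prove the following by noetherian induction on closed subsets $\Sigma\subseteq\operatorname{Sym}^sX$ over $k_0$: there are $Z$ and $C$ such that (2.2.1) holds whenever $P\notin Z$ and $Q\in\Sigma$.

We may assume that $\Sigma$ is irreducible. By induction, we may also discard any proper closed subset of $\Sigma$. We may therefore suppose that the reduced incidence variety $\Sigma'\subseteq\Sigma\times X$ is finite étale over $\Sigma$. Its fiber over $Q$ is $\operatorname{Spec}k(P)$. So if any such $Q$ exists, then $\Sigma'$ is irreducible and has degree $s$.

If $\Sigma'$ does not dominate $X$, add the closure of its image to $Z$. Otherwise, choose a resolution $Y$ of the closure of $\Sigma$, and let $Y'$ be its normalization in $\Sigma'$. We choose $Y$ so that the branch locus and the image of the pull-back of $D$ lie in a simple normal crossings divisor $B$. We regard $Y$ as a variety over its field of constants, which embeds in $k$ whenever $Y$ has a $k$-rational point.

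Outside a proper closed subset of $Y$, we have $h_H(Q)\le c\,h_A(P)+O(1)$ for some $c$. Lemma 7.2, applied with $\epsilon/c$, then gives (2.2.1). ∎
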